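\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\def\E{\mathbb{E}}
\def\Cov{\mathrm{Cov}}
\def\KL{\mathrm{KL}}
\def\TV{d_{\mathrm{TV}}}
\def\Avg{\mathrm{Avg}}
\def\Im{\mathrm{Im}\,}
\def\Re{\mathrm{Re}\,}
\def\Msc{\mathcal{M}}
\def\Dsc{\mathcal{D}}
\def\Zsc{\mathcal{Z}}
\def\bX{\mathbf{X}}
\def\bgamma{\boldsymbol{\gamma}}

\title{Learning Ferromagnetic Ising Models with Unknown Latent Structure up to the Uniqueness Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the estimation of the joint law of $n$ observed spins in a ferromagnetic Ising model whose remaining spins are \emph{never} observed. The graph, the parameters and the number of latent spins are all unknown. We assume only that the degrees are at most $\Delta$, the couplings lie in $[0,\beta]$ and the external fields are bounded. Earlier polynomial time methods require a locally tree-like graph or Markov blankets of bounded size. We remove both requirements whenever $(\Delta-1)\tanh\beta<1$. In this regime, a LASSO fitted to monomials that are screened by products of covariances attains Kullback--Leibler error $\epsilon$ with sample size and running time polynomial in $n/\epsilon$, however many latent spins there are. When $(\Delta-1)\tanh\beta>1$, we prove that every statistical query algorithm has complexity $n^{\Omega(\log n/\log\log n)}$, even for total variation error $1/3$ and polynomially many latent spins. Our estimator is itself a statistical query algorithm. Within that class, the tree uniqueness threshold is therefore the exact boundary of polynomial time learnability.
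\end{abstract}

\section{Introduction}

\subsection{Background}

Ising models are a standard description of dependent binary data. When every variable is observed and the degrees are bounded, the model can be learned in polynomial time at any fixed temperature \citep{Bresler,Vuffray,KM}. Latent variables change the problem considerably, since summing them out creates interactions of high order among the observed ones. \citet{BMV} showed that basic reconstruction tasks for general Markov random fields then become computationally hard.

Positive results have accordingly relied on the shape of the latent part of the graph. \citet{BMS} allow latent vertices that are well separated from one another. \citet{KDDC} treat trees, and \citet{AV} treat graphs of large girth under correlation decay. The work closest to ours is that of \citet{BKM}, who identified \emph{ferromagnetism}, that is, nonnegativity of the couplings, as a source of tractability. They assume nonnegative external fields, and \citet{Goel} allows fields of both signs. These results hold at every temperature. However, they require each observed vertex to have a Markov blanket of bounded size, reached by latent paths of bounded length. \citet{BKM} note that large connected sets of latent vertices lie outside their analysis, and they ask whether deeper ferromagnetic models admit provable algorithms. We study this question for undirected models of bounded degree, with \emph{no} further restriction on the latent structure.

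\subsection{A Motivating Example (Deep Networks with One Observed Layer)}

Consider a sparse ferromagnetic network with many layers, of which only the first is recorded. A concrete case is a cube in $\mathbb{Z}^3$ observed on one face, with the positions of the observed spins withheld. Every pair of observed spins is joined by a latent path, so a Markov blanket may contain all the other observed spins. The girth is four. None of the results above applies, even at very high temperature.

Correlation decay does not resolve the difficulty by itself. To estimate the joint law, we need each conditional probability to an accuracy that is polynomially small in $n$. The spins that matter at this accuracy lie within distance of order $\log n$, and in a general graph there are polynomially many of them. A regression on all their interactions of order up to $\log n$ has $n^{\Theta(\log n)}$ coefficients. One has to determine which interactions matter without seeing the graph that generates them.

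\subsection{Contributions of this Paper}

We show that pairwise covariances suffice for this purpose. In the uniqueness regime $(\Delta-1)\tanh\beta<1$, every interaction that matters can be arranged in a sequence along which the product of successive covariances is at least inverse polynomial. There are only polynomially many such sequences. This yields a polynomial time estimator with no condition on girth, depth, Markov blankets or the smallest nonzero coupling.

We also show that the restriction on the temperature cannot be relaxed for statistical query algorithms. For every $\beta$ with $(\Delta-1)\tanh\beta>1$, we construct ferromagnetic models that these algorithms cannot learn in polynomial time. There is no such transition when all spins are observed, or when the Markov blankets are small and local. The lower bound uses external fields of both signs, and it is not a hardness result for all algorithms.

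Section \ref{sec:setup} gives the model and the approximation theorem on which our method rests. Section \ref{sec:est} presents the estimator and its guarantees, Section \ref{sec:lower} the lower bound, and Section \ref{sec:disc} a discussion. Supporting lemmas and all proofs are in Appendices \ref{app:lemmas}--\ref{app:lower}.

\section{Problem Set-Up}\label{sec:setup}

\emph{Notations.} We write $[n]=\{1,\dots,n\}$ and $x_T=\prod_{j\in T}x_j$, with $x_\emptyset=1$. Total variation distance and Kullback--Leibler divergence are denoted by $\TV$ and $\KL$. The expectation of a function $F$ under a law $\nu$ is also written $\nu F$.

\subsection{Model Assumptions}

Let $(U,E)$ be a finite graph with $[n]\subseteq U$, and let $\sigma\in\{\pm1\}^U$ have the law
\begin{equation}\label{eq:model}
\mu(\sigma)\;\propto\;\exp\Big(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_{u\in U}h_u\sigma_u\Big).
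\end{equation}
The data are independent copies of $\bX=(\sigma_1,\dots,\sigma_n)$, and the target is its law $P$.

\begin{assumption}[Bounded Ferromagnetic Model]\label{ass:model}
For known constants $\Delta\geq3$, $\beta>0$ and $B\geq0$, all degrees are at most $\Delta$, $0\leq J_{uv}\leq\beta$ and $|h_u|\leq B$. We denote the class of such models by $\Msc(\Delta,\beta,B)$.
\end{assumption}

We treat $(\Delta,\beta,B)$ as fixed, and define
\[
\vartheta=(\Delta-1)\tanh\beta,\qquad a=e^{-4(B+\Delta\beta)},\qquad b=\tanh(B+\Delta\beta).
\]
The value $\vartheta=1$ is the uniqueness threshold of the zero-field Ising model on the $\Delta$-regular tree.

\begin{remark}[The Target of Estimation]
Assumption \ref{ass:model} does not bound $|U|$, and the graph is not identifiable from $P$. For instance, a latent vertex of degree two with no field can be replaced by a single edge. We therefore estimate $P$ itself, in a form that can be evaluated and sampled.
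\end{remark}

\subsection{Basic Foundations of Our Approach}

The law $P$ is determined by the regression functions
\[
m_i(x)=\E(X_i\mid X_1=x_1,\dots,X_{i-1}=x_{i-1}),\qquad i\in[n],
\]
which satisfy $|m_i|\leq b$. All covariances are nonnegative by the FKG inequality. We call an $n\times n$ matrix $W$ \emph{admissible} if
\[
\Cov(X_j,X_l)\;\leq\;W_{jl}\;\leq\;\min\{1,\;\Cov(X_j,X_l)+2/n\}\qquad\forall\;j,l.
\]
Given an integer $m$ and a level $\tau\in(0,1)$, we \emph{retain} a sequence $j_1,\dots,j_l\in[i-1]$ of length $0\leq l\leq m$ if
\begin{equation}\label{eq:screen}
W_{ij_1}W_{j_1j_2}\cdots W_{j_{l-1}j_l}\;\geq\;\tau.
\end{equation}
The empty sequence is always retained. The \emph{dictionary} $\Dsc_i$ consists of all sets $T$ contained in $\{j_1,\dots,j_l\}$ for some retained sequence.

\begin{theorem}\label{thm:approx}
Suppose that Assumption \ref{ass:model} holds and $\vartheta<1$. There are constants $r\in(0,1)$ and $A,\chi\geq2$, depending only on $(\Delta,\beta)$, with the following property. For $\eta\in(0,1)$, let
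\begin{equation}\label{eq:tuning}
m=\min\{l\geq1:r^l\leq(1-r)\eta\},\qquad\tau=\eta^2(a/A)^{2m},\qquad\Lambda=A^m.
\end{equation}
Then, for every admissible $W$ and every $i\in[n]$,
\begin{enumerate}[(i)]
\item $|\Dsc_i|\leq K\equiv(m+1)(2\chi)^m/\tau$, and $\Dsc_i$ can be listed in time polynomial in $nK$;
\item there is a vector $\bgamma=(\gamma_T)_{T\in\Dsc_i}$ with $\|\bgamma\|_1\leq\Lambda$ and
\[
\max_x\Big|m_i(x)-\sum_{T\in\Dsc_i}\gamma_Tx_T\Big|\;\leq\;2\eta.
\]
\end{enumerate}
\end{theorem}

The proof is in Appendix \ref{app:approx}. Since $m=O\{\log(2/\eta)\}$, both $K$ and $\Lambda$ are polynomial in $1/\eta$. They depend on neither $n$ nor $|U|$.

\begin{remark}[The Roles of Uniqueness and Ferromagnetism]
Uniqueness gives an expansion of $m_i$ over connected subgraphs with at most $m$ edges. These subgraphs are unknown and may be almost entirely latent. Ferromagnetism makes their observed vertices detectable. A walk that traverses each edge of a subgraph twice visits all its observed vertices, and the FKG inequality bounds the resulting product (\ref{eq:screen}) from below in terms of the squared weight of the subgraph. Squaring the weight costs only a polynomial factor.
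\end{remark}

\section{The Screened LASSO Estimator}\label{sec:est}

\subsection{The Estimator}

Fix $\eta$, choose $(m,\tau,\Lambda)$ by (\ref{eq:tuning}), and split the data into two parts of $N$ observations each. From the first part, compute the empirical covariances $\widehat C_{jl}$, set $W_{jl}=\min(1,\widehat C_{jl}+1/n)$, and form the dictionaries $\Dsc_i$. If the listing exceeds the bounds in Theorem \ref{thm:approx}(i), stop and return the uniform law.

From the second part, compute the empirical second moment matrix $\widehat\Gamma_i$ of the vector $\{X_i,(X_T)_{T\in\Dsc_i}\}$, and denote its population version by $\Gamma_i$. Let $\widehat\bgamma_i$ minimize, to within $\eta^2$, the squared loss
\begin{equation}\label{eq:lasso}
\widehat L_i(\bgamma)=(1,-\bgamma')\,\widehat\Gamma_i\,(1,-\bgamma')'\qquad\mbox{subject to}\quad\|\bgamma\|_1\leq\Lambda.
\end{equation}
This is the constrained form of the LASSO \citep{Tib}. Let $\widehat m_i(x)$ be $\sum_T\widehat\gamma_{i,T}x_T$ truncated to $[-b,b]$. Our estimator is
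\[
\widehat P(x)\;=\;\prod_{i=1}^n\frac{1+x_i\widehat m_i(x)}{2}.
\]
It needs no normalizing constant and can be sampled one coordinate at a time.

\subsection{Theoretical Properties}

We give a deterministic bound and then its probabilistic consequence. Both are proved in Appendix \ref{app:est}.

\begin{theorem}\label{thm:det}
Suppose that Assumption \ref{ass:model} holds and $\vartheta<1$. If $W$ is admissible and all entries of the matrices $\widehat\Gamma_i-\Gamma_i$ are at most $\xi\equiv\eta^2/(1+\Lambda)^2$ in absolute value, then
\[
\KL(P\,\|\,\widehat P)\;\leq\;\frac{7n\eta^2}{1-b^2}.
\]
\end{theorem}

\begin{theorem}\label{thm:upper}
Suppose that Assumption \ref{ass:model} holds and $\vartheta<1$. For $\epsilon,\zeta\in(0,1)$, take $\eta^2=\epsilon(1-b^2)/(7n)$ and
\[
N=\Big\lceil\max\big[18n^2\log(4n^2/\zeta),\;2\xi^{-2}\log\{4n(K+1)^2/\zeta\}\big]\Big\rceil.
\]
Then $\KL(P\,\|\,\widehat P)\leq\epsilon$ with probability at least $1-\zeta$. The sample size and the number of arithmetic operations are at most $(2n/\epsilon)^C\log(2/\zeta)$, where $C$ depends only on $(\Delta,\beta,B)$.
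\end{theorem}

By Pinsker's inequality, the same conclusion holds for total variation error, with a different $C$. The tuning parameters involve only $n$, $\epsilon$ and the bounds $(\Delta,\beta,B)$.

\section{A Lower Bound Beyond the Threshold}\label{sec:lower}

A \emph{statistical query} algorithm \citep{Kearns,FGRVX} accesses $P$ by adaptively choosing functions $F:\{\pm1\}^n\to[-1,1]$. For each of them, it receives an arbitrary number within a given tolerance of $PF$. The algorithm may be randomized, and its other computations are unrestricted.

\begin{remark}[Statistical Query Form of the Estimator]\label{rem:sq}
Our estimator uses the data only through moments. It suffices to query the first two moments of $\bX$ with tolerance $1/(3n)$, and the entries of $\Gamma_i$ with tolerance $\xi/\{2(K+1)\}$. Adding $\xi/2$ to the diagonal then gives a positive semidefinite $\widehat\Gamma_i$ that satisfies the condition of Theorem \ref{thm:det}. Hence, for $\vartheta<1$, the number of queries, the inverse tolerance and the running time are all polynomial.
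\end{remark}

\begin{theorem}\label{thm:lower}
Suppose that $\vartheta>1$ and $B>0$. There are constants $c,C>0$ such that the following holds for all large $n$. Suppose that a statistical query algorithm returns, with probability at least $2/3$, a law $\widehat P$ with $\TV(P,\widehat P)\leq1/3$, for every model in $\Msc(\Delta,\beta,B)$ with $n$ observed vertices and $|U|\leq n^C$. Then it makes more than $n^{c\log n/\log\log n}$ queries, or it uses a tolerance smaller than $n^{-c\log n/\log\log n}$.
\end{theorem}

The proof, in Appendix \ref{app:lower}, has two steps. We first build a dense ferromagnet whose observed spins are split into two secret groups. Latent spins couple the members of each group, and direct edges between the groups make the pairwise interactions equal. Up to a negligible error, the secret then survives only in a term of degree about $\log n/\log\log n$. We next simulate this model with degree $\Delta$ and couplings at most $\beta$. The usual phase gadgets have inverse polynomial error, which could reveal the secret. We chain them to make the error exponentially small.

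\begin{remark}[The Obstruction is Computational]
Rounding the parameters covers the models of Theorem \ref{thm:lower}, to any fixed accuracy in total variation, by $\exp(n^{O(1)})$ laws. A minimum distance estimator \citep{DL} therefore learns them from polynomially many observations, in exponential time.
\end{remark}

\section{Discussion}\label{sec:disc}

Theorems \ref{thm:upper} and \ref{thm:lower} determine, for $B>0$ and all $\vartheta\neq1$, whether $\Msc(\Delta,\beta,B)$ can be learned by a polynomial time statistical query algorithm. The answer depends only on $\vartheta$.

\medskip\noindent\emph{Discussions on the Model Assumptions.}
The exponent in Theorem \ref{thm:upper} is not optimized, and our bound on it diverges as $\vartheta\uparrow1$. When the Markov blankets are small and local, the methods of \citet{BKM} and \citet{Goel} remain preferable. They are faster, recover the blankets and work at all temperatures.

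\medskip\noindent\emph{Possible Extensions of Our Approach.}
We have not settled the critical case $\vartheta=1$, nor the case $\vartheta>1$ with all fields of one sign. The signs of the fields are known to matter for approximating the partition function \citep{JS,GJ}, and they may matter here as well. It is also open whether Theorem \ref{thm:lower} extends to all efficient algorithms under a standard hardness assumption.

\medskip\noindent\emph{Other Related Areas of Work.}
Our expansion uses the interpolation method of \citet{Barvinok}. \citet{PR} made that method polynomial on a \emph{known} graph by enumerating connected subgraphs, and the rule (\ref{eq:screen}) replaces this enumeration when the graph is unknown and latent. Low degree regression was used for restricted Boltzmann machines by \citet{GKK}. Hiding a direction from low order moments is the approach to statistical query lower bounds of \citet{DKS}. The difficulty in our setting is to do so with nonnegative couplings. Phase gadgets go back to \citet{Sly}. A computational phase transition for a different task, learning to sample from Ising models, is studied by \citet{RV}.

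\appendix

\section{Supporting Lemmas for the Main Proofs}\label{app:lemmas}

Notation introduced within a proof is local to its appendix. Lemma \ref{lem:zero} is a version of known zero-freeness results \citep{LSS,SS}, and we prove it in the form we need using the recursion of \citet{Weitz}. Bounds like those in Lemma \ref{lem:cov}(i) appear in \citet{BMS} and \citet{Goel}.

\begin{lemma}[Zero-Freeness]\label{lem:zero}
Let $\vartheta<1$. There is $\delta=\delta(\Delta,\beta)\in(0,1)$ with the following property. Take any graph with degrees at most $\Delta$, and fix the values of any set of spins. If the couplings are complex numbers within distance $\delta$ of $[0,\beta]$, and $|\Im h_u|\leq\delta$ for all $u$, then the partition function $\Zsc$ is nonzero. Moreover, the complex mean $\langle\sigma_v\rangle$ defined by (\ref{eq:model}) satisfies $|\langle\sigma_v\rangle|\leq1$ for all $v$.
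\end{lemma}

\begin{proof}
Put $\delta=(1-\vartheta)\kappa/4$ and $\omega=(\Delta-1)\kappa+\delta$, with $\kappa>0$ so small that $2\omega^2\leq(1-\vartheta)\kappa/2$ and $\Delta\kappa+2\delta\leq\pi/4$. On the strip $|\Im z|\leq\pi/4$, we have $\Re\cosh z>0$, $|\tanh z|\leq1$ and $|\tanh'z|\leq2$. Define
\[
f(y,t)=\tfrac12\{\log\cosh(y+t)-\log\cosh(y-t)\}.
\]
Let $|\Im y|\leq\omega$ and $|t-t_0|\leq\delta$, where $t_0\in[0,\beta]$. Then $|\partial_tf|\leq1$. For real $y$,
\[
0\leq\partial_yf(y,t_0)=\frac{\sinh2t_0}{\cosh2y+\cosh2t_0}\leq\tanh\beta,
\]
and hence $|\partial_yf(y,t_0)|\leq\tanh\beta+2\omega$ for $|\Im y|\leq\omega$. Since $f(\Re y,t_0)$ is real,
\begin{equation}\label{eq:contract}
|\Im f(y,t)|\;\leq\;(\tanh\beta+2\omega)\omega+\delta\;\leq\;\vartheta\kappa+2\delta+2\omega^2\;\leq\;\kappa.
\end{equation}

For a free vertex $v$, let $\Zsc_v^\pm$ be the parts of $\Zsc$ with $\sigma_v=\pm1$. We show, by induction on the number of free vertices, that $\Zsc\neq0$ and that $\Zsc_v^+/\Zsc_v^-=e^{2y}$ with $|\Im y|\leq\deg(v)\kappa+\delta$. With no free vertex, $\Zsc$ is a single exponential.

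Otherwise, let $v$ have neighbors $u_1,\dots,u_d$ and couplings $t_1,\dots,t_d$. Replace $v$ by $d$ leaves with no field, one for each neighbor. Let $\Zsc_j$ be the partition function with the first $j$ leaves fixed to $+1$ and the others to $-1$. By induction $\Zsc_j\neq0$, and
\[
\Zsc_v^+/\Zsc_v^-=e^{2h_v}\prod_{j=1}^d\Zsc_j/\Zsc_{j-1}.
\]
If $u_j$ is fixed, the $j$th factor is $e^{\pm2t_j}$. If $u_j$ is free, it is $e^{2f(y_j,t_j)}$, where $e^{2y_j}$ is the ratio at $u_j$ after the $j$th leaf is deleted. In that graph $u_j$ has degree at most $\Delta-1$, so $|\Im y_j|\leq\omega$. The bound on $\Im y$ now follows from (\ref{eq:contract}). Finally, $|\Im y|\leq\pi/4$ gives $\Zsc=\Zsc_v^-(1+e^{2y})\neq0$ and $|\langle\sigma_v\rangle|=|\tanh y|\leq1$.
\end{proof}

\begin{lemma}[Covariance Bounds]\label{lem:cov}
Under Assumption \ref{ass:model}, let $C_{uv}=\Cov(\sigma_u,\sigma_v)\in[0,1]$. Then
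\begin{enumerate}[(i)]
\item $C_{uv}\geq C_{uw}C_{wv}$ for all $u,v,w$, and $C_{uv}\geq aJ_{uv}$ for every edge $uv$;
\item if $\vartheta<1$, then $\sum_{v\in U}C_{uv}\leq1/\delta$ for every $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a ferromagnetic model with arbitrary fields, increasing functions are nonnegatively correlated \citep{FKG}. Conditioning on spins gives another such model, and conditional means increase with the conditioning spins. Hence, if $\mathcal F$ is generated by any set of spins, both terms in
\[
C_{uv}=\E\{\Cov(\sigma_u,\sigma_v\mid\mathcal F)\}+\Cov\{\E(\sigma_u\mid\mathcal F),\E(\sigma_v\mid\mathcal F)\}
\]
are nonnegative. If $\mathcal F$ is generated by $\sigma_w$, the second term is $C_{uw}C_{wv}/C_{ww}\geq C_{uw}C_{wv}$. If it is generated by all spins except $\sigma_u$ and $\sigma_v$, the conditional covariance is $8\sinh(2J_{uv})/z^2$, where $z\leq4e^{2(B+\Delta\beta)}$ is the partition function of the two remaining spins. This proves (i).

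For (ii), add a complex number $s$ to every field. By Lemma \ref{lem:zero}, $\langle\sigma_u\rangle$ is holomorphic and bounded by one on $|s|\leq\delta$. Its derivative at zero is $\sum_vC_{uv}$, and Cauchy's estimate applies.
\end{proof}

Let $Q_\theta$ denote the law of independent signs with common mean $\theta$.

\begin{lemma}[Phase Gadgets]\label{lem:gadget}
Let $\vartheta>1$ and let $e^{-2\beta}$ be rational. There is $\theta_0\in(0,1)$ with the following property. For every $t$, there is a graph of size polynomial in $t$, with degrees at most $\Delta$ and with $t$ terminals of degree at most $\Delta-1$, such that under couplings $\beta$ and zero fields the terminal spins have law
\[
\rho(x)\,\{Q_{\theta_0}(x)+Q_{-\theta_0}(x)\}/2,\qquad\mbox{where}\quad\rho(-x)=\rho(x),\quad|\rho(x)-1|\leq\theta_0/2.
\]
\end{lemma}

\begin{proof}
We use \citet[Definitions 6--7 and Lemma 9 of the arXiv version]{Cai}, for the zero-field model with couplings $-\beta$ and the terminals on one side of the graph. That result provides constants $-1<\theta^-<\theta^+<1$ such that, for all $t$ and $\epsilon$, there is a bipartite graph of size polynomial in $t/\epsilon$, with the stated degree bounds, and a function $Y(\sigma)\in\{+,-\}$ with two properties. Each value of $Y$ has probability at least $(1-\epsilon)/2$. Given $Y=\pm$, the ratio of the law of the terminals to $Q_{\theta^\pm}$ lies in $[1-\epsilon,1+\epsilon]$ at every point.

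Reversing all spins on the other side changes the couplings to $+\beta$ and leaves the terminals unchanged. The law of the terminals is symmetric. As $t\to\infty$, their average concentrates near $\theta^+$ and $\theta^-$, with positive mass near each. Therefore $\theta^+=-\theta^-\equiv\theta_0$. Taking $\epsilon=\theta_0/6$ gives the claim.
\end{proof}

\section{Proof of Theorem \ref{thm:approx}}\label{app:approx}

Let $\chi=2+1/\delta$. By Lemma \ref{lem:cov}(ii), the row sums of $W$ are at most $\chi$. The products (\ref{eq:screen}) over sequences of length $l$ therefore sum to at most $\chi^l$, so at most $(m+1)\chi^m/\tau$ sequences are retained. Each contributes at most $2^m$ sets. Since $W_{jl}\leq1$, every prefix of a retained sequence is retained, and a depth-first search lists them all. This proves (i).

\medskip\noindent\emph{Expansion over connected subgraphs.}
Fix the spins in $[i-1]$ to the values $x$, and let $M_x(t)$ be the mean of $\sigma_i$ under complex couplings $t=(t_e)_{e\in E}$. Thus $M_x(J)=m_i(x)$. By Lemma \ref{lem:zero} and Cauchy's estimate, near the origin
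\[
M_x(t)=\sum_{\alpha}c_\alpha(x)t^\alpha,\qquad|c_\alpha(x)|\leq\delta^{-|\alpha|},
\]
where $\alpha$ ranges over multi-indices on $E$. Let $G_\alpha$ be the graph formed by $i$ and the edges with $\alpha_e>0$. To compute $c_\alpha$, we may set all other couplings to zero. The mean of $\sigma_i$ then involves only the component of $i$. Hence $c_\alpha=0$ unless $G_\alpha$ is connected. In that case $c_\alpha(x)$ depends only on the coordinates in the set $T_\alpha$ of vertices of $G_\alpha$ that lie in $[i-1]$, and $|T_\alpha|\leq|\alpha|$.

If $G_\alpha$ is connected, Euler's theorem gives a closed walk from $i$ that traverses each edge $e$ exactly $2\alpha_e$ times. This walk determines $\alpha$. There are thus at most $\Delta^{2k}$ connected multi-indices with $|\alpha|=k$.

\medskip\noindent\emph{Analytic continuation.}
The series need not converge at $t=J$. However, $F(z)=M_x(zJ)$ is holomorphic and bounded by one on the open $(\delta/\beta)$-neighborhood $\Omega$ of $[0,1]$. Let $\Psi$ map the unit disc conformally onto $\Omega$, with $\Psi(0)=0$ and $\Psi(r)=1$ for some $r\in(0,1)$. Then $|\Psi|\leq R_0\equiv1+\delta/\beta$.

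The Taylor coefficients of $F\circ\Psi$ are bounded by one. Truncating its series at degree $m$ and evaluating at $r$ therefore approximates $F(1)$ to within $r^{m+1}/(1-r)\leq\eta$. Let $\omega_k$ be the value at $r$ of the series of $\Psi^k$ truncated at degree $m$, so that $|\omega_k|\leq R_0^k/(1-r)$. Since $\Psi(0)=0$, we obtain
\begin{equation}\label{eq:expand}
\Big|m_i(x)-\sum_{|\alpha|\leq m}\omega_{|\alpha|}J^\alpha c_\alpha(x)\Big|\;\leq\;\eta\qquad\forall\;x.
\end{equation}
The $c_\alpha$ are real, so we may replace each $\omega_k$ by its real part. Choose $A=A(\Delta,\beta)$ so that, for every $m\geq1$,
\begin{equation}\label{eq:A}
\{2\max(1,\beta)\}^m\,(1-r)^{-1}\sum_{k=0}^m(\Delta^2R_0/\delta)^k\;\leq\;A^m.
\end{equation}

\medskip\noindent\emph{Screening.}
Delete from (\ref{eq:expand}) all terms with $J^\alpha<\eta A^{-m}$. By (\ref{eq:A}), this changes the sum by at most $\eta$. For a remaining connected $\alpha$, list $T_\alpha$ as $j_1,\dots,j_l$ in the order of first visits by the closed walk. Applying Lemma \ref{lem:cov}(i) along the walk, and using that covariances are at most one, gives
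\[
W_{ij_1}\cdots W_{j_{l-1}j_l}\;\geq\;\prod_{e\in E}C_e^{2\alpha_e}\;\geq\;a^{2m}(J^\alpha)^2\;\geq\;\tau.
\]
All subsets of $T_\alpha$ thus belong to $\Dsc_i$. The function $c_\alpha$ is a linear combination of the at most $2^m$ corresponding monomials, with coefficients bounded by $\delta^{-|\alpha|}$. By (\ref{eq:A}), the coefficients of the remaining sum have $L_1$ norm at most $A^m$. This proves (ii). \qed

\section{Proofs of Theorem \ref{thm:det} and Theorem \ref{thm:upper}}\label{app:est}

Let $L_i$ be the loss (\ref{eq:lasso}) with $\Gamma_i$ in place of $\widehat\Gamma_i$. On the constraint set, $|\widehat L_i-L_i|\leq\xi(1+\Lambda)^2=\eta^2$. Also, $L_i(\bgamma)$ differs from $\E\{m_i(\bX)-\sum_T\gamma_TX_T\}^2$ by a constant. We compare $\widehat\bgamma_i$ with the vector in Theorem \ref{thm:approx}(ii), and note that truncation to $[-b,b]$ cannot increase the error. This gives
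\[
\E\{m_i(\bX)-\widehat m_i(\bX)\}^2\;\leq\;4\eta^2+2\eta^2+\eta^2\;=\;7\eta^2,
\]
where the expectation is over a new observation. For signs with means $u$ and $v$, the Kullback--Leibler divergence is at most the chi-squared divergence, which is $(u-v)^2/(1-v^2)$. The chain rule now proves Theorem \ref{thm:det}. \qed

\medskip
By Hoeffding's inequality, an average of $N$ independent signs deviates from its mean by more than $t$ with probability at most $2e^{-Nt^2/2}$. Apply this with $t=1/(3n)$ to the at most $n^2$ nontrivial first and second moments of $\bX$. With probability at least $1-\zeta/2$, all empirical covariances are within $1/n$ of their targets, and $W$ is admissible. Conditionally on the first part of the data, apply it with $t=\xi$ to the at most $n(K+1)^2$ entries of the matrices $\widehat\Gamma_i$. The conditions of Theorem \ref{thm:det} thus hold with probability at least $1-\zeta$.

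Finally, $K$, $\Lambda$ and $1/\xi$ are polynomial in $n/\epsilon$. Problem (\ref{eq:lasso}) is a convex quadratic program over an $L_1$ ball, which projected gradient descent solves to accuracy $\eta^2$ in polynomially many steps. This proves Theorem \ref{thm:upper}. \qed

\section{Proof of Theorem \ref{thm:lower}}\label{app:lower}

Decreasing $\beta$ only shrinks the class, so we may assume that $e^{-2\beta}$ is rational. For a law $\nu$ on signs, let $\nu^\theta$ be the law obtained by reversing each coordinate independently with probability $(1-\theta)/2$. The constants $c,C>0$ may change from line to line.

\subsection{A Dense Ferromagnet with a Hidden Partition}

\begin{lemma}\label{lem:dense}
Fix $c_*\in(0,1)$. Let $p$ be large and $k=\lfloor\log p/(7\log\log p)\rfloor$. There are laws $\nu_0$ and $\nu_s$, $s\in\{\pm1\}^p$, on $\{\pm1\}^p$ with the following properties. Each is a marginal of a ferromagnetic Ising model in which the number of spins, the couplings and the absolute fields are at most $p^2$. Further, for every $\theta\in[c_*,1]$,
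\begin{enumerate}[(i)]
\item $\E_s|\nu_s^\theta F-\nu_0^\theta F|\leq Cp^{-k/2}$ for every fixed $F$ with $|F|\leq1$, where $s$ is uniform;
\item $\TV(\nu_s^\theta,\nu_0^\theta)\geq2/p$ for every $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $\E$ and $\|\cdot\|_q$ refer to uniform $x\in\{\pm1\}^p$. Let $R=\lceil\log p\rceil$ and $\epsilon_0=e^{-40}$, and define
\begin{gather*}
v=p^{-1/2}\sum_jx_j,\qquad u=p^{-1/2}\sum_js_jx_j,\qquad w(x)=e^{3v^2/32},\\
\varphi_s(x)=\epsilon_0R^{-k}p^{-k/2}\sum_{|T|=k}s_Tx_T.
\end{gather*}
We construct $\nu_s$ to be nearly proportional to $w(1+\varphi_s)$. Since $v$ is subgaussian, $\E w^2\leq(1-3/8)^{-1/2}<2$. Parseval's identity and Bonami's inequality \citep[Chapter 9]{OD} give
\begin{equation}\label{eq:phi}
\epsilon_0^2(R^2k)^{-k}\leq\|\varphi_s\|_2^2\leq R^{-2k},\qquad\|\varphi_s\|_4\leq3^{k/2}R^{-k}\leq1.
\end{equation}
Call a quantity \emph{negligible} if it is $O(e^{-cR^2})$. Since $k\log p=o(R^2)$, it remains negligible after multiplication by $p^k$.

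\medskip\noindent\emph{Step 1: a supermodular weight.}
For complex $\zeta$ with $|\zeta|=1/R$, put
\[
\lambda=\sqrt p\,\mathrm{artanh}(\zeta/\sqrt p),\qquad\omega=(R\zeta)^{-k}(1-\zeta^2/p)^{p/2},
\]
so that $|\lambda|\leq2/R$ and $|\omega|\leq2$. Let $\Avg$ denote the average over this circle. Extracting the coefficient of $\zeta^k$ from the identity $\prod_j(1+\zeta s_jx_j/\sqrt p)=(1-\zeta^2/p)^{p/2}e^{\lambda u}$ gives
\begin{equation}\label{eq:gen}
\varphi_s(x)=\epsilon_0\,\Avg(\omega e^{\lambda u}).
\end{equation}
Define $\psi(D)=\epsilon_0\,\Avg(\omega e^{16\lambda D-8\lambda^2})$, which is real for real $D$ by conjugation. For $|D|\leq R$ and $j=0,1,2$, we have $|\psi^{(j)}(D)|\leq\frac12(32/R)^j$. For $(Z_1,Z_2)\in[-R,R]^2$, let $S=(Z_1+Z_2)/2$, $D=(Z_1-Z_2)/2$ and
\[
g(Z_1,Z_2)=-4S^2-8D^2+\log\{1+\psi(D)\}.
\]
Then $\partial_1\partial_2g=\frac14(\partial_S^2-\partial_D^2)g=2+O(R^{-2})>0$.

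\medskip\noindent\emph{Step 2: the Ising model.}
We use a unary encoding familiar from graph cut methods \citep{Ishikawa}. Take two strings $z,z'$ of $2R^2$ latent spins each, and set $Z_1=(2R)^{-1}\sum_lz_l$ and $Z_2=(2R)^{-1}\sum_lz_l'$. Call a string \emph{ordered} if it is nonincreasing. Pairs of ordered strings correspond bijectively to the points of $\mathbb L=R^{-1}\mathbb Z^2\cap[-R,R]^2$.

Write $g_{l,l'}=g(-R+l/R,-R+l'/R)$, $I_l=(1+z_l)/2$ and $I'_l=(1+z'_l)/2$, and define
\begin{align*}
\widetilde g(z,z')={}&g_{0,0}+\sum_l(g_{l,0}-g_{l-1,0})I_l+\sum_{l'}(g_{0,l'}-g_{0,l'-1})I'_{l'}\\
&+\sum_{l,l'}(g_{l,l'}-g_{l-1,l'}-g_{l,l'-1}+g_{l-1,l'-1})I_lI'_{l'}.
\end{align*}
By telescoping, $\widetilde g=g(Z_1,Z_2)$ on ordered strings. Its quadratic coefficients are positive by Step 1, and the sum of all its absolute coefficients is polynomial in $R$.

Let $t_1=(v+u)/2$ and $t_2=(v-u)/2$. These are $p^{-1/2}$ times the sums of the $x_j$ over $\{s_j=1\}$ and $\{s_j=-1\}$. Give $(x,z,z')$ the weight $e^{H}$, where
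\[
H=\frac{t_1t_2}{8}+Z_1t_1+Z_2t_2+\widetilde g(z,z')-p^2\sum_{l<2R^2}\big\{(1-I_l)I_{l+1}+(1-I'_l)I'_{l+1}\big\}.
\]
Every product of two spins in $H$ has a nonnegative coefficient, and the size bounds hold for large $p$. Let $\nu_s$ be the marginal law of $x$. Define $\nu_0$ in the same way, with $\psi$ replaced by zero and $s=(1,\dots,1)$.

\medskip\noindent\emph{Step 3: summing out the latent spins.}
Apart from the last sum, the terms of $H$ total at most $p$ in absolute value. For each $x$, the pairs containing a string that is not ordered thus have total weight at most $e^{-p^2/2}$. For the other pairs, use $t_1t_2/8=(v^2-u^2)/32$ and $Z_1t_1+Z_2t_2=Sv+Du$. Completing squares shows that their total weight is exactly
\[
w(x)\big[\Theta(0)+\epsilon_0\,\Avg\{\omega e^{\lambda u}\Theta(\lambda)\}\big],\qquad
\Theta(\lambda)=\sum_{\mathbb L}e^{-4(S-v/8)^2-8(D-u/16-\lambda)^2}.
\]
Let $I_*$ be the integral of $e^{-4S^2-8D^2}$ over $(Z_1,Z_2)\in\mathbb R^2$. If the sum is extended to all of $R^{-1}\mathbb Z^2$, Poisson summation shows that it equals $I_*R^2\{1+O(e^{-cR^2})\}$, uniformly in real $u,v$ and in $|\lambda|\leq2/R$. Indeed, the term with frequency $\ell\in\mathbb Z^2$ has relative size at most $\exp(-cR^2|\ell|^2+C|\ell|)$. If $|u|,|v|\leq R$, the real center of the Gaussian lies in $[-R/4,R/4]^2$, so the terms outside $\mathbb L$ have negligible sum.

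Let $f_s(x)$ be the total weight of $x$ divided by $I_*R^2$. Since $1+\psi\leq3/2$, we have $0\leq f_s\leq2w$ everywhere. By (\ref{eq:gen}), $|f_s-w(1+\varphi_s)|\leq Cwe^{-cR^2}$ when $|u|,|v|\leq R$. The complementary event has probability at most $4e^{-R^2/2}$. H\"older's inequality, with the $L_2$ norm of $w$ and the $L_4$ norm of $\varphi_s$, therefore yields
\begin{equation}\label{eq:L1}
\|f_s-w(1+\varphi_s)\|_1=O(e^{-cR^2}).
\end{equation}
Likewise, $\nu_0$ is within negligible total variation distance of the law $\nu_*\propto w$.

\medskip\noindent\emph{Step 4: the two conclusions.}
Let $A_s=\E\{w(1+\varphi_s)\}$, which lies in $[3/4,2]$ by (\ref{eq:phi}). For $|F|\leq p^k$, (\ref{eq:L1}) gives
\begin{equation}\label{eq:diff}
\nu_sF-\nu_0F=A_s^{-1}\,\E\{(F-\nu_*F)w\varphi_s\}+O(e^{-cR^2}).
\end{equation}
For a function $G$ that does not depend on $s$, orthogonality of the $s_T$ and Bessel's inequality give
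\[
\E_s\big[\{\E(G\varphi_s)\}^2\big]\;\leq\;p^{-k}\sum_{|T|=k}\{\E(Gx_T)\}^2\;\leq\;p^{-k}\|G\|_2^2.
\]
Taking $G=(F-\nu_*F)w$ proves (i) for $\theta=1$. The general case follows by averaging $F$ over the noise.

For (ii), take $F=\varphi_s$ in (\ref{eq:diff}). Since $w\geq1$ and $\E\varphi_s=0$,
\[
\E\{(\varphi_s-\nu_*\varphi_s)w\varphi_s\}=\E\{w(\varphi_s-\nu_*\varphi_s)^2\}\geq\|\varphi_s\|_2^2.
\]
The noise multiplies the mean of $\varphi_s$ by $\theta^k$, so $\nu_s^\theta\varphi_s-\nu_0^\theta\varphi_s\geq c_*^k\|\varphi_s\|_2^2/3$. The densities of $\nu_s$ and $\nu_0$ relative to the uniform law are at most $4w$, and noise contracts $L_2$. By (\ref{eq:phi}), the second moment of $\varphi_s$ is therefore at most $8$ under both noisy laws. The Cauchy--Schwarz inequality now gives
\[
\TV(\nu_s^\theta,\nu_0^\theta)\;\geq\;\frac{(\nu_s^\theta\varphi_s-\nu_0^\theta\varphi_s)^2}{32}\;\geq\;c\Big(\frac{c_*^2}{R^4k^2}\Big)^k\;\geq\;p^{-6/7-o(1)}.
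\]
This proves (ii).
\end{proof}

\subsection{Reduction of the Degree}

\begin{lemma}\label{lem:reduce}
Let $\vartheta>1$ and $B>0$. There are $c_*\in(0,1)$ and $C$ such that, for every integer $M\geq2$, some $\theta\in[c_*,1]$ has the following property. Let $\nu$ be a ferromagnetic Ising model in which the number of spins, the couplings and the absolute fields are at most $M$. Then a model in $\Msc(\Delta,\beta,B)$ with at most $M^C$ vertices has a marginal within total variation distance $e^{-M}$ of $\nu^\theta$.
\end{lemma}

\begin{proof}
\emph{Step 1: a gadget with exponentially small error.}
Fix integers $q$ and $H$. Arrange in a line $qH$ copies of the graph of Lemma \ref{lem:gadget}, each with $H$ left terminals, $H$ right terminals and one spare terminal. Match the right terminals of each copy to the left terminals of the next, using couplings $\beta$. The spare terminals of copies $H,2H,\dots,qH$ are called \emph{ports}.

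Expand the mixture in Lemma \ref{lem:gadget} by attaching an auxiliary sign $y_l$ to copy $l$. If $x^l$ denotes the terminal spins of that copy, the joint weight is $\prod_l\rho(x^l)Q_{y_l\theta_0}(x^l)$ times the factors of the matching edges. Recall that $\rho\in[1/2,3/2]$.

Suppose that the factors $\rho$ of copies $l$ and $l+1$ are replaced by one. The total weight of the event $y_ly_{l+1}=\pm1$ is then a constant times $(1\pm\theta_0^2\tanh\beta)^H$. The constant is the same for both signs, as is seen by reversing all variables in the copies after $l$. Restoring the two factors gives
\[
\Pr(y_l\neq y_{l+1})\;\leq\;9\Big(\frac{1-\theta_0^2\tanh\beta}{1+\theta_0^2\tanh\beta}\Big)^H.
\]

Now condition on $y_l=1$ for all $l$. Let $\xi_l$ consist of the right terminals of copy $l-1$ and the left and spare terminals of copy $l$, for $1\leq l\leq qH+1$, omitting copies that do not exist. The only factor involving both $\xi_l$ and $\xi_{l+1}$ is $\rho(x^l)$. Hence $(\xi_l)$ is a Markov chain, and at each step all transition laws dominate one third of a common law. The joint law of the ports is thus within total variation distance $q(2/3)^H$ of the product of its marginals.

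Given all other terminals, the odds of a port being $+1$ equal $(1+\theta_0)/(1-\theta_0)$, up to a factor of at most $(1+\theta_0/2)/(1-\theta_0/2)$. The means $\theta_1,\dots,\theta_q$ of the ports therefore lie in $[c_*,1-c_*]$, where $c_*>0$ depends only on $\theta_0$.

The case $y_l\equiv-1$ is symmetric. The unconditional law of the ports is consequently within total variation distance $CqHe^{-cH}$ of
\begin{equation}\label{eq:mix}
\frac12\sum_{y=\pm1}\prod_{j=1}^q\frac{1+\theta_jy\sigma_j}{2}.
\end{equation}
Every probability in (\ref{eq:mix}) is at least $(c_*/2)^q$. For some $H=O(q+M)$, the ratio of the two laws is thus within $e^{-3M}$ of one at every point.

\medskip\noindent\emph{Step 2: assembling the model.}
Replace each spin of $\nu$ by one copy of this gadget. Suppose first that (\ref{eq:mix}) is exact, with $y$ representing the spin. Join port $j$ of one gadget to port $l$ of another by a coupling $J\in[0,\beta]$. Summing out these two ports leaves a factor proportional to
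\[
1+\theta_j\theta_l\tanh(J)\,yy'\;\propto\;e^{J'yy'},\qquad\tanh J'=\theta_j\theta_l\tanh J.
\]
Similarly, a field $h\in[-B,B]$ at port $j$ leaves a field $h'$ on $y$, with $\tanh h'=\theta_j\tanh h$. Thus all $J'\in[0,c]$ and $h'\in[-c,c]$ are attainable, for a constant $c>0$. Contributions from distinct ports add. With $q=O(M^2)$ ports per gadget, each used at most once, we can realize all couplings and fields of $\nu$ exactly while leaving the first port of each gadget unused. The first ports then have law $\nu^{\theta_1}$.

We choose $q$ and $H$ as functions of $M$ alone, so $\theta=\theta_1$ does not depend on $\nu$. The degrees are at most $\Delta$, and the size is polynomial in $M$. Replacing (\ref{eq:mix}) by the true law changes each probability by a factor of at most $\{(1+e^{-3M})/(1-e^{-3M})\}^M\leq1+e^{-M}$.
\end{proof}

\subsection{Completion of the Proof}

Let $p=\lfloor n^{1/4}\rfloor$, and apply Lemma \ref{lem:reduce} with $M=p^2$ to the models of Lemma \ref{lem:dense}. We obtain models in $\Msc(\Delta,\beta,B)$ of polynomial size, with $p$ observed spins and observed laws $P_0$ and $P_s$. They satisfy
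\begin{equation}\label{eq:two}
\E_s|P_sF-P_0F|\leq Cp^{-k/2}\quad\mbox{for }|F|\leq1,\qquad\TV(P_s,P_0)\geq1/p.
\end{equation}
Take $p^3$ disjoint copies with independent uniform secrets $\mathbf s=(s^1,\dots,s^{p^3})$, and add $n-p^4$ isolated observed spins with no field. Let $\overline P_{\mathbf s}$ be the observed law, and let $\overline P_0$ be the corresponding law built from $P_0$.

The Hellinger affinity of $P_s$ and $P_0$ is at most $(1-p^{-2})^{1/2}$, and affinities multiply over independent copies. Hence $\TV(\overline P_{\mathbf s},\overline P_0)\geq1-e^{-p/2}$. On the other hand, fix a query $F$ and replace the copies one at a time. At step $l$, integrating $F$ over the other copies gives a function that is bounded by one and independent of $s^l$. By (\ref{eq:two}),
\begin{equation}\label{eq:hybrid}
\E_{\mathbf s}|\overline P_{\mathbf s}F-\overline P_0F|\;\leq\;Cp^{3-k/2}.
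\end{equation}

Suppose that a successful algorithm makes at most $p^{k/8}$ queries, each with tolerance at least $p^{-k/8}$. Run it with the exact answers for $\overline P_0$. Its queries are then independent of $\mathbf s$. By (\ref{eq:hybrid}), Markov's inequality and a union bound, all these answers are also valid for $\overline P_{\mathbf s}$, except with probability $Cp^{3-k/4}=o(1)$.

Consider the oracle for $\overline P_{\mathbf s}$ that returns $\overline P_0F$ whenever this is valid, and $\overline P_{\mathbf s}F$ otherwise. With the same internal randomness, the two runs have the same output with probability $1-o(1)$. Each run succeeds with probability at least $2/3$. With probability at least $1/3-o(1)$, a single law is therefore within $1/3$ of both $\overline P_0$ and $\overline P_{\mathbf s}$. This is impossible, since their distance exceeds $2/3$. As $p^{k/8}\geq n^{c\log n/\log\log n}$, the proof is complete. \qed

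\end{document}
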